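\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Uniqueness of the Uniform Structure of $L^p$, $p>2$, via $X_p$ Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $2<p<\infty$, we prove that a subspace of $L^p$ containing a bi-Lipschitz copy of one sufficiently fine net of the unit ball of $L^p$ contains an isomorphic copy of $L^p$. It follows that every Banach space that is uniformly homeomorphic, or coarsely equivalent, to $L^p$ is isomorphic to $L^p$. This settles, for $p>2$, a problem left open by Johnson, Lindenstrauss and Schechtman.
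\end{abstract}

\maketitle

\section{Introduction}

Naor and Schechtman \cite{NS} showed that Rosenthal's inequality, which
governs much of the linear structure of $L^p$ for $p>2$, has a purely
metric form, the metric $X_p$ inequality. Naor \cite{Naor} found its
sharp scaling parameter, and Areshidze \cite{Are} and, independently,
Zhang and Yang \cite{ZY} found the optimal order of its constant. These
inequalities restrict the spaces that can be embedded in $L^p$. They
hold in every subspace of $L^p$, however, and so leave open a more basic
question: does the large-scale metric structure of $L^p$ determine
$L^p$ as a Banach space?

A Banach space $Y$ is \emph{determined by its uniform structure} if every
Banach space uniformly homeomorphic to $Y$ is isomorphic to $Y$. Enflo
\cite{Enflo} proved that Hilbert space has this property. Ribe showed
that a uniform homeomorphism always preserves the finite-dimensional
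subspaces up to a fixed distortion \cite{Ribe76}, but that it need not
preserve the isomorphism class of a separable space \cite{Ribe84}. For
$1<p<\infty$, Heinrich and Mankiewicz \cite{HM} showed that a space
uniformly homeomorphic to $L^p$ is isomorphic to a complemented subspace
of $L^p$. When $p\ne2$ this leaves uncountably many candidates
\cite{BRS}. Bourgain \cite{Bourgain} for $p<2$, and Gorelik
\cite{Gorelik} for $p>2$, excluded $\ell^p$. Kalton and Randrianarivony
\cite{KR} showed that $L^p$ does not even admit a coarse Lipschitz
embedding into $\ell^p\oplus\ell^2$.

Johnson, Lindenstrauss and Schechtman \cite{JLS} proved that $\ell^p$ is
determined by its uniform structure for $1<p<\infty$. The same question
for $L^p$ was left open, and to our knowledge it has not been answered
for any $p\in(1,\infty)$ other than $2$. See \cite[Chapter~10]{BL} and
\cite{GLZ} for accounts of the subject.

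We answer the question positively in the range $2<p<\infty$ of the $X_p$
inequality. The main step is the following theorem.

\begin{theorem}[Dimension-free discretization]\label{thm:main}
For every $2<p<\infty$ there are $c_p,C_p>0$ with the following property.
Let $D\ge1$, let $0<\delta\le c_pD^{-C_p}$, and let $X$ be a closed
subspace of $L^p$. If some $\delta$-net of the unit ball of $L^p$ embeds
into $X$ with distortion at most $D$, then $X$ contains a subspace
isomorphic to $L^p$.
\end{theorem}

In Bourgain's discretization theorem \cite{Bourgain,GNS}, the mesh needed
to pass from a net to a linear embedding tends to zero with the
dimension. Here one fixed mesh produces an infinite-dimensional linear
embedding, although no differentiation is available at that scale.

The proof uses the $X_p$ inequality in the direction opposite to the
usual one. We smooth the embedding along a Gaussian random step function
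and control its gradient by Bessel's inequality. This follows the
smoothing arguments of \cite{MN,NS,Naor} and the use of Bessel's
inequality in \cite{Are}. Since the embedding is bounded below, the
diagonal term of the $X_p$ inequality must then be large, however fine
the steps are.

This yields many almost disjoint vectors of $X$ at each depth, but no
relation between different depths. To obtain one, we write the Gaussian
function as a sum of $K$ independent layers whose depths are themselves
random. Changing one layer costs $K^{-1/2}$, and $K\cdot K^{-p/2}$ is
small. The comparison of exponents is the one behind the concentration
theorem of Kalton and Randrianarivony \cite{KR}; we exploit it through an
inequality of Lata{\l}a and Oleszkiewicz \cite{LO}. The outcome is a
single random measure with nontrivial atomic part, from which we build a
copy of the Haar system. This last step is modelled on the linear theory
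in \cite{ES,Kalton,HOS} and \cite[Section~9]{JMST}.

Combined with classical structure theorems, Theorem~\ref{thm:main} shows
that for $2<p<\infty$ the space $L^p$ is determined by its uniform
structure, and even by its coarse structure. This is
Theorem~\ref{thm:unique} below. We do not settle the uniqueness problem
for $1<p<2$, where Theorem~\ref{thm:main} is false.

Section~2 fixes notation and states the inequalities that we use.
Theorem~\ref{thm:main} is proved in Section~3, and the uniqueness theorem
is deduced from it in Section~4.

\section{Preliminaries}

\subsection{Notation and the Cantor set}

Scalars are real and subspaces are closed. Except in the concluding
paragraphs of Section~4, we fix $2<p<\infty$ and put
$$
q=\frac p2>1.
$$
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $p$, and
$A\asymp B$ if both $A\lesssim B$ and $B\lesssim A$.

Let $\Delta=\{-1,1\}^{\mathbb N}$, with its uniform probability measure
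$\mu$. Let $\cD_l$ be the partition of $\Delta$ into the $2^l$
\emph{cells} determined by the first $l$ coordinates. A set \emph{has
level $l$} if it is a union of cells of $\cD_l$. Every clopen set has
level $l$ for all large $l$.

We realize the domain of our embeddings as $L^p(\Delta,\mu)$, and the
target $X$ as a subspace of $L^p[0,1]$. Points of $[0,1]$ are denoted by
$\omega$. Let $\cC(X)$ be the closure in $L^q[0,1]$ of the set
$$
\{v_1^2+\dots+v_n^2:\ n\in\mathbb N,\ v_1,\dots,v_n\in X\}.
$$
This is a closed convex cone, so it is also weakly closed.

The symbol $\E$ refers to auxiliary randomness. Conditional expectation
on $[0,1]$ with respect to a $\sigma$-algebra $\cF$ is written $E_{\cF}$.
For a random element $\Phi$ of an $L^p$ space, put
$$
\tn{\Phi}=\bigl(\E\|\Phi\|_p^p\bigr)^{1/p}.
$$
Let $\gamma\ge1$ be the $L^p$ norm of a standard Gaussian variable. If
$(h_\alpha)$ is a finite orthonormal family of real random variables,
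then Bessel's inequality at each point, followed by Jensen's inequality,
gives
\begin{equation}\label{eq:bessel}
\Bigl\|\Bigl(\sum_\alpha\bigl(\E[h_\alpha\Phi]\bigr)^2\Bigr)^{1/2}\Bigr\|_p
\le
\bigl\|(\E\Phi^2)^{1/2}\bigr\|_p
\le
\tn{\Phi}.
\end{equation}

\subsection{Martingales and the $X_p$ inequality}

We use the martingale form of Rosenthal's inequality \cite{Rosenthal},
due to Burkholder \cite{Burkholder}.

\begin{theorem}[Burkholder--Rosenthal inequality]\label{thm:BR}
If $(d_n)$ is a finite martingale difference sequence in $L^p$ with
respect to a filtration $(\cF_n)_{n\ge0}$, then
$$
\Bigl\|\sum_n d_n\Bigr\|_p
\asymp
\Bigl\|\sum_n E_{\cF_{n-1}}d_n^2\Bigr\|_q^{1/2}
+
\Bigl(\sum_n\|d_n\|_p^p\Bigr)^{1/p}.
$$
\end{theorem}

Let $(b_j)$ be finitely many nonnegative numbers, and let $S$ contain
each index independently with probability $\eta$. Apply
Theorem~\ref{thm:BR} to $d_j=\pm b_j\one_{\{j\in S\}}$, with independent
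random signs, and use Jensen's inequality in the signs. This gives the
linear $X_p$ inequality in the form
\begin{equation}\label{eq:Xp}
\Bigl(\E\Bigl(\sum_{j\in S}b_j^2\Bigr)^{q}\Bigr)^{1/p}
\lesssim
\sqrt\eta\,\Bigl(\sum_jb_j^2\Bigr)^{1/2}
+
\eta^{1/p}\Bigl(\sum_jb_j^p\Bigr)^{1/p}.
\end{equation}

We also need the following extension of the Efron--Stein inequality. It
is proved in \cite{LO}; see also \cite[Chapter~14]{BLM}.

\begin{theorem}[Lata{\l}a--Oleszkiewicz]\label{thm:LO}
Let $1<r\le2$. Let $Z\ge0$ be a function of independent random elements
$z_1,\dots,z_K$, with $\E Z^r<\infty$. If $\E_i$ denotes integration in
$z_i$ alone, then
$$
\E Z^r-(\E Z)^r
\le
\sum_{i=1}^K\E\bigl[\E_iZ^r-(\E_iZ)^r\bigr].
$$
\end{theorem}

\subsection{Nonlinear embeddings}

A \emph{$\delta$-net} is a maximal $\delta$-separated subset. A map
$\phi$ between metric spaces has \emph{distortion at most $D$} if, for
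some $s>0$ and all $x,y$,
$$
\frac sD\,d(x,y)\le d(\phi(x),\phi(y))\le s\,d(x,y).
$$
A map $F$ between Banach spaces is a \emph{coarse Lipschitz embedding}
if, for some $L\ge1$ and all $x,y$,
\begin{equation}\label{eq:CL}
\frac1L\|x-y\|-L\le\|F(x)-F(y)\|\le L\|x-y\|+L.
\end{equation}

Banach spaces $Y$ and $X$ are \emph{coarsely equivalent} if there are
maps $F:Y\to X$ and $F':X\to Y$, each sending pairs at distance at most
$1$ to pairs at uniformly bounded distance, such that $F'\circ F$ and
$F\circ F'$ are at bounded distance from the identity maps. Subdividing
segments shows that $F$ and $F'$ satisfy the upper bound in
\eqref{eq:CL}, and hence also the lower bound. The same argument shows
that uniformly homeomorphic Banach spaces are coarsely equivalent.

\section{Proof of Theorem~\ref{thm:main}}

The theorem is the combination of two propositions. The first is
nonlinear and the second is linear. A map $U$ on the clopen subsets of
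$\Delta$ is called \emph{additive} if $U(B\cup B')=U(B)+U(B')$ whenever
$B$ and $B'$ are disjoint.

\begin{proposition}\label{prop:nonlinear}
Under the hypotheses of Theorem~\ref{thm:main}, for suitable $c_p$ and
$C_p$, there are $a_0>0$ and an additive map $U$ from the clopen subsets
of $\Delta$ to $\cC(X)$ such that
\begin{equation}\label{eq:atomic}
\sum_{\substack{A\in\cD_l\\A\subseteq B}}\|U(A)\|_q^q\ge a_0
\end{equation}
for every $l$ and every set $B$ of level $l$ with $\mu(B)\ge1/2$.
\end{proposition}

\begin{proposition}\label{prop:linear}
Let $X$ be a subspace of $L^p$ for which such a map $U$ exists. Then $X$
contains a subspace isomorphic to $L^p$.
\end{proposition}

The model case is $X=L^p$ and $U(B)=\one_B$.

\subsection{A comparison of moments}

The next lemma bounds an $L^2$ norm from below in terms of an $L^p$ norm,
for functions of many variables none of which has much influence. It is
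related in spirit to the hypercontractivity for global functions of
\cite{KLLM}. What matters for us is that the constants do not depend on
the underlying probability spaces.

\begin{lemma}\label{lem:moments}
Let $a,b,\Lambda>0$, and let $K$ be an integer with
\begin{equation}\label{eq:K}
2^p\Lambda^pK^{1-p/2}\le\frac a4.
\end{equation}
Let $z=(z_1,\dots,z_K)$ have independent entries, let $\Theta$ be a
finite measure space, and let $w=w(z,\theta)\ge0$ be measurable. Let
$w^{(i)}$ be obtained from $w$ by replacing $z_i$ with an independent
copy. Suppose that
$$
a\le\int_\Theta\E w^p\le b^p
\qquad\text{and}\qquad
\int_\Theta\E|w-w^{(i)}|^p\le\Bigl(\frac{\Lambda}{\sqrt K}\Bigr)^p
\quad(1\le i\le K).
$$
Then
$$
\int_\Theta(\E w^2)^{q}\ge a_0,
$$
where $a_0>0$ depends only on $p,a,b,\Lambda$.
\end{lemma}

\begin{proof}
Choose $s$ with $\max\{2,p/2\}<s<p$ and
$$
p2^p(p-s)b^{p-2}\Lambda^2\le\frac a4.
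$$
We first claim that if $Y\ge0$ is a random variable in $L^p$, $Y'$ is an
independent copy, $m=\|Y\|_p$ and $d=\|Y-Y'\|_p$, then
\begin{equation}\label{eq:one}
\E Y^p-(\E Y^s)^{p/s}
\le
p2^p(p-s)\,m^{p-2}d^2+2^pd^p.
\end{equation}
By homogeneity we may take $m=1$. Convexity gives
$(\E Y^s)^{p/s}\ge1+\frac ps(\E Y^s-1)$. So the left side of
\eqref{eq:one} is at most $\E\varphi(Y)$, where
$$
\varphi(u)=u^p-1-\frac ps(u^s-1),
\qquad
\varphi'(u)=pu^{s-1}(u^{p-s}-1).
$$
For $0<u\le2$ we have $|u^{p-s}-1|\le(p-s)2^{p-s}|\log u|$ and
$u|\log u|\le2|u-1|$. Since $s\ge2$, it follows that
$|\varphi'(u)|\le p2^{p-1}(p-s)|u-1|$ in this range, and $\varphi(1)=0$.
For $u>2$ we have $\varphi(u)\le u^p\le2^p(u-1)^p$. Thus, for all
$u\ge0$,
$$
\varphi(u)\le p2^p(p-s)(u-1)^2+2^p|u-1|^p.
$$
Finally, $|u-\|Y'\|_p|\le\|u-Y'\|_p$ for every $u\ge0$. Hence
$\|Y-1\|_2\le\|Y-1\|_p\le d$, and \eqref{eq:one} follows.

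For almost every $\theta$, apply Theorem~\ref{thm:LO} with $Z=w^s$ and
$r=p/s$, and estimate the $i$th summand by \eqref{eq:one} in the variable
$z_i$. Integrate over $\Theta$, and use H\"older's inequality with
exponents $p/(p-2)$ and $p/2$ on the term $m^{p-2}d^2$. We obtain
$$
\int_\Theta\bigl[\E w^p-(\E w^s)^{p/s}\bigr]
\le
K\Bigl(p2^p(p-s)b^{p-2}\frac{\Lambda^2}{K}
+2^p\frac{\Lambda^p}{K^{p/2}}\Bigr)
\le\frac a2.
$$
Define $\vartheta\in(0,1)$ by $1/s=\vartheta/2+(1-\vartheta)/p$. Two
applications of H\"older's inequality now give
$$
\frac a2
\le
\int_\Theta(\E w^s)^{p/s}
\le
\Bigl(\int_\Theta(\E w^2)^{q}\Bigr)^{\vartheta}b^{p(1-\vartheta)},
$$
which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nonlinear}}

We shall choose $\sigma\in(0,1)$ and then $K\in\mathbb N$, both depending
only on $p$ and $D$. Put $t=K^{-1/2}$ and $\varepsilon=\sqrt\delta$, and
assume that
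\begin{equation}\label{eq:small}
\varepsilon\le\min\{\sigma,t\}.
\end{equation}

Let $\mathcal N$ be the given net. After scaling, its embedding
$\phi:\mathcal N\to X$ satisfies
$$
\frac1D\|x-y\|_p\le\|\phi(x)-\phi(y)\|_p\le\|x-y\|_p.
$$
The net is countable, so there is a Borel map $\nu$ from the unit ball to
$\mathcal N$ with $\|\nu(x)-x\|_p\le\delta$. Let $R$ be the radial
retraction of $L^p(\Delta)$ onto its unit ball. It is $2$-Lipschitz, and
$\|R(x)-x\|_p\le\|x\|_p^2$. Define $f:L^p(\Delta)\to X$ by
$$
f(x)=\frac1{2\varepsilon}\,\phi\bigl(\nu(R(\varepsilon x))\bigr).
$$
Then $f$ is bounded and Borel, and for all $x,y\in L^p(\Delta)$,
\begin{equation}\label{eq:f}
\frac{\|x-y\|_p}{2D}-\varepsilon\bigl(1+\|x\|_p^2+\|y\|_p^2\bigr)
\le
\|f(x)-f(y)\|_p
\le
\|x-y\|_p+\varepsilon.
\end{equation}

Fix $\bk=(k_1,\dots,k_K)\in\mathbb N^K$. Let $J$ be the set of pairs
$\alpha=(i,I)$ with $1\le i\le K$ and $I\in\cD_{k_i}$, and put
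$u_{i,I}=t\one_I$. Let $(g_\alpha)_{\alpha\in J}$ and
$(h_\alpha)_{\alpha\in J}$ be independent standard Gaussian variables,
and set
$$
G=\sum_{\alpha\in J}g_\alpha u_\alpha,
\qquad
H=\sum_{\alpha\in J}h_\alpha u_\alpha.
$$
The terms of $G$ with first index $i$ form its \emph{$i$th layer} $G_i$,
and $H_i$ is defined in the same way. At each point of $\Delta$, the
value of $G$ is a standard Gaussian variable. Hence
\begin{equation}\label{eq:G}
\tn{G}=\gamma,
\qquad
\tn{G_i}=\gamma t,
\qquad
\E\|G\|_p^{2p}\lesssim1,
\end{equation}
where the last estimate uses Jensen's inequality. The same holds for $H$.

For $x\in L^p(\Delta)$, define
$$
V_\alpha(\bk,x)=\frac1\sigma\,\E\bigl[h_\alpha f(x+\sigma H)\bigr]\in X.
$$
If $B$ has level $l$ and $l\le\min_ik_i$, put
$$
W_B(\bk,x)
=
\Bigl(\sum_{\substack{(i,I)\in J\\ I\subseteq B}}V_{i,I}(\bk,x)^2\Bigr)^{1/2}
\in L^p[0,1].
$$
Thus $W_B^2$ belongs to $\cC(X)$ and is additive in $B$.

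\begin{lemma}\label{lem:upper}
We have $\|W_\Delta(\bk,x)\|_p\le2\gamma$. If $\bk$ and $\bk'$ differ in
at most one entry, and all their entries are at least $l$, then
$$
\Bigl(\sum_{A\in\cD_l}\|W_A(\bk,x)-W_A(\bk',x')\|_p^p\Bigr)^{1/p}
\le
\frac{\|x-x'\|_p+7\gamma t}{\sigma}.
$$
\end{lemma}

\begin{proof}
Since $\E h_\alpha=0$, we may subtract $f(x)$ from $f(x+\sigma H)$ in the
definition of $V_\alpha$. Then \eqref{eq:bessel} and \eqref{eq:f} give
$$
\|W_\Delta(\bk,x)\|_p\le\frac{\sigma\gamma+\varepsilon}{\sigma}\le2\gamma.
$$

Suppose that $k_j=k_j'$ for $j\ne i$. Write $V_\alpha,W_A$ for the
functions attached to $(\bk,x)$, and $V'_\alpha,W'_A$ for those attached
to $(\bk',x')$. By the triangle inequality in Euclidean space, at each
point of $[0,1]$,
$$
\begin{aligned}
\Bigl(\sum_{A\in\cD_l}|W_A-W_A'|^p\Bigr)^{1/p}
&\le
\Bigl(\sum_{A\in\cD_l}|W_A-W_A'|^2\Bigr)^{1/2}\\
&\le
\Bigl(\sum_{j\ne i}\sum_I|V_{j,I}-V'_{j,I}|^2\Bigr)^{1/2}
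+\Bigl(\sum_I|V_{i,I}|^2\Bigr)^{1/2}
+\Bigl(\sum_I|V'_{i,I}|^2\Bigr)^{1/2}.
\end{aligned}
$$
Let $H'$ be the Gaussian function attached to $\bk'$, chosen to have the
same coefficients as $H$ outside the $i$th layer. Apply
\eqref{eq:bessel} to $f(x+\sigma H)-f(x'+\sigma H')$. This shows that the
first term on the right has $L^p$ norm at most
$$
\sigma^{-1}\bigl(\|x-x'\|_p+2\sigma\gamma t+\varepsilon\bigr).
$$
Since $H-H_i$ is independent of the variables $h_{i,I}$,
$$
V_{i,I}
=
\frac1\sigma\,\E\Bigl[h_{i,I}\bigl(f(x+\sigma H)-f(x+\sigma(H-H_i))\bigr)\Bigr].
$$
So the second term has norm at most
$\sigma^{-1}(\sigma\gamma t+\varepsilon)$, again by \eqref{eq:bessel}, and
so does the third. Add these estimates and use $\sigma\le1\le\gamma$ and
$\varepsilon\le t$.
\end{proof}

We next use the lower bound in \eqref{eq:f}.

\begin{lemma}\label{lem:lower}
There is $C_1\ge1$, depending only on $p$, such that the following holds
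with
$$
\sigma=(4C_1D)^{-p/(p-2)},
\qquad
a=(2C_1D)^{-p}.
$$
If $l\le\min_ik_i$, and $B$ has level $l$ and $\mu(B)\ge1/2$, then
$$
\Sigma:=\sum_{\substack{A\in\cD_l\\A\subseteq B}}\tn{W_A(\bk,G)}^p\ge a.
$$
\end{lemma}

\begin{proof}
For $y\in\mathbb R^J$, put
$$
\Psi(y)=\E f\Bigl(\sum_\alpha y_\alpha u_\alpha+\sigma H\Bigr).
$$
This is the convolution of a bounded Borel function on $\mathbb R^J$ with
a Gaussian density, so it is smooth. Writing
$x=\sum_\alpha y_\alpha u_\alpha$, we have
\begin{equation}\label{eq:Psi}
\partial_\alpha\Psi(y)=V_\alpha(\bk,x),
\qquad
\|\Psi(y)-f(x)\|_p\le\sigma\gamma+\varepsilon\le2\gamma\sigma.
\end{equation}

Let $\eta\in(0,1)$. Independently of everything else, select each cell
$A\in\cD_l$ contained in $B$ with probability $\eta$, independently for
different cells. Let $S$ be the set of selected cells, and let $J_S$
consist of the pairs $(i,I)\in J$ for which $I$ lies in a selected cell.
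Let $g'$ be an independent copy of $g=(g_\alpha)$. For
$0\le\tau\le\pi/2$, define $g(\tau)\in\mathbb R^J$ by
$$
g_\alpha(\tau)=
\begin{cases}
g_\alpha\cos\tau+g'_\alpha\sin\tau,&\alpha\in J_S,\\
g_\alpha,&\alpha\notin J_S.
\end{cases}
$$
Put $G^S=\sum_\alpha g_\alpha(\pi/2)u_\alpha$. This has the same law as
$G$. Given $S$, the value of $G-G^S$ is Gaussian with variance $2$ on the
selected cells and is zero elsewhere. Hence
$$
\tn{G-G^S}^p=2^{p/2}\gamma^p\eta\,\mu(B)\ge\eta.
$$
By \eqref{eq:f}, \eqref{eq:G}, \eqref{eq:Psi} and
$\varepsilon\le\sigma$, it follows that
\begin{equation}\label{eq:low1}
\frac{\eta^{1/p}}{D}
\lesssim
\tn{\Psi(g(\pi/2))-\Psi(g(0))}+\sigma.
\end{equation}

We estimate the right side by the rotation argument of Maurey and Pisier
\cite{Pisier}. We have
$$
\frac{d}{d\tau}\Psi(g(\tau))
=
\sum_{\alpha\in J_S}\dot g_\alpha(\tau)\,\partial_\alpha\Psi(g(\tau)).
$$
Given $S$, the vectors $g(\tau)$ and
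$(\dot g_\alpha(\tau))_{\alpha\in J_S}$ are independent standard Gaussian
vectors. Integrating first in the second of them, at each point of
$[0,1]$, we obtain
$$
\tn{\Psi(g(\pi/2))-\Psi(g(0))}
\le
\frac{\pi\gamma}{2}
\Bigl(\E\int_0^1\Bigl(\sum_{A\in S}W_A(\bk,G)^2\Bigr)^{q}\,d\omega\Bigr)^{1/p}.
$$
Now apply \eqref{eq:Xp} for fixed $G$ and $\omega$, and use
$\|W_\Delta\|_p\le2\gamma$. Together with \eqref{eq:low1}, this gives
$$
\frac{\eta^{1/p}}{D}
\le
C_1\bigl(\sqrt\eta+\sigma+\eta^{1/p}\Sigma^{1/p}\bigr),
$$
where $C_1\ge1$ depends only on $p$. Take $\sigma$ as in the statement
and $\eta=\sigma^2$. Then $C_1(\sqrt\eta+\sigma)=\eta^{1/p}/(2D)$, and so
$\Sigma\ge(2C_1D)^{-p}$.
\end{proof}

Fix $\sigma$ and $a$ as in Lemma~\ref{lem:lower}, and put
$$
b=2\gamma,
\qquad
\Lambda=\frac{9\gamma}{\sigma}.
$$
Let $K$ be the least positive integer satisfying \eqref{eq:K}, and let
$a_0$ be given by Lemma~\ref{lem:moments}. Both $1/\sigma$ and $K$ are
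bounded by a constant times a power of $D$, with the constant and the
exponent depending only on $p$. Thus \eqref{eq:small} holds when
$\delta\le c_pD^{-C_p}$, for suitable $c_p$ and $C_p$.

We can now define $U$. For a clopen set $B$, put
$$
U^{\bk}(B)=\E\,W_B(\bk,G)^2
$$
if $B$ has level $\min_ik_i$, and put $U^{\bk}(B)=0$ otherwise. These
functions belong to $\cC(X)$ and have $L^q$ norm at most $4\gamma^2$. Fix
a free ultrafilter $\mathcal U$ on $\mathbb N$. Since $L^q$ is reflexive,
we may take the iterated weak limit
$$
U(B)=\lim_{k_1\to\mathcal U}\cdots\lim_{k_K\to\mathcal U}U^{\bk}(B).
$$
The map $U$ is additive and takes values in $\cC(X)$.

It remains to prove \eqref{eq:atomic}. A lower bound on norms need not
survive a weak limit, so we approximate $U$ in norm by averages. Fix $l$,
a set $B$ as in \eqref{eq:atomic}, and $\zeta>0$. We claim that there are
finitely supported probability measures $\pi_1,\dots,\pi_K$ on
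$\{l,l+1,\dots\}$ such that
\begin{equation}\label{eq:mazur}
\Bigl\|U(A)-\int U^{\bk}(A)\,d\pi_1(k_1)\cdots d\pi_K(k_K)\Bigr\|_q\le\zeta
\qquad(A\in\cD_l).
\end{equation}
Indeed, let $U^{k_1,\dots,k_j}$ be the result of taking only the limits in
$k_{j+1},\dots,k_K$, viewed as an element of the finite product
$(L^q)^{\cD_l}$ with the maximum norm. Suppose that
$\pi_1,\dots,\pi_{j-1}$ have been chosen. The average of
$U^{k_1,\dots,k_{j-1},k}$ against these measures converges weakly, as
$k\to\mathcal U$, to the average of $U^{k_1,\dots,k_{j-1}}$. By Mazur's
theorem, a finite convex combination over $k\ge l$ lies within $\zeta/K$
of this limit in norm. Let $\pi_j$ be the corresponding measure. After
$K$ steps we have \eqref{eq:mazur}.

Now let the entries $k_i$ be independent, with laws $\pi_i$. Given $\bk$,
let $G$ be the Gaussian function defined above. The pairs
$z_i=(k_i,G_i)$ are independent. Let
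$$
\Theta=[0,1]\times\{A\in\cD_l:A\subseteq B\},
\qquad
w\bigl(z,(\omega,A)\bigr)=W_A(\bk,G)(\omega),
$$
where $\Theta$ carries the product of Lebesgue measure and counting
measure. Since $\sum_AW_A^p\le W_\Delta^p$, Lemmas~\ref{lem:upper}
and~\ref{lem:lower} give
$$
a\le\int_\Theta\E w^p\le b^p.
$$
Replacing $z_i$ by an independent copy changes only one entry of $\bk$.
By \eqref{eq:G}, it changes $G$ by at most $2\gamma t$ in the norm
$\tn{\cdot}$. Therefore Lemma~\ref{lem:upper} gives
$$
\Bigl(\int_\Theta\E|w-w^{(i)}|^p\Bigr)^{1/p}
\le
\frac{9\gamma t}{\sigma}
=
\frac{\Lambda}{\sqrt K}.
$$
Lemma~\ref{lem:moments} now yields
$$
\sum_{\substack{A\in\cD_l\\A\subseteq B}}
\Bigl\|\int U^{\bk}(A)\,d\pi_1(k_1)\cdots d\pi_K(k_K)\Bigr\|_q^q
=
\int_\Theta(\E w^2)^q
\ge a_0.
$$
The constant $a_0$ does not depend on $l$, $B$ or $\zeta$. Letting
$\zeta\to0$ in \eqref{eq:mazur} proves \eqref{eq:atomic}, and with it
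Proposition~\ref{prop:nonlinear}.

\subsection{Proof of Proposition~\ref{prop:linear}}

There are countably many clopen sets. So, for almost every $\omega$, the
function $B\mapsto U(B)(\omega)$ is nonnegative and finitely additive. By
compactness it extends to a finite Borel measure $U_\omega$ on $\Delta$.
For a Borel set $F$, write $U(F)(\omega)=U_\omega(F)$. The monotone class
theorem and dominated convergence show that $U(F)$ is measurable and
belongs to $\cC(X)$.

For $\xi\in\Delta$, let $A_l(\xi)$ be the cell of $\cD_l$ containing
$\xi$. The function
$$
m_\omega(\xi)=U_\omega(\{\xi\})=\lim_{l\to\infty}U_\omega(A_l(\xi))
$$
is jointly measurable in $(\omega,\xi)$. Let $U^{\mathrm{at}}_\omega$ be
the atomic part of $U_\omega$, that is, its restriction to
$\{m_\omega>0\}$. Write
$U^{\mathrm{at}}(F)(\omega)=U^{\mathrm{at}}_\omega(F)$. Define two finite
Borel measures on $\Delta$ by
$$
\lambda(F)=\int_0^1U_\omega(\Delta)^{q-1}U_\omega(F)\,d\omega,
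\qquad
\kappa(F)=\int_0^1\sum_{\xi\in F}m_\omega(\xi)^q\,d\omega.
$$
Then $\kappa\le\lambda$. If $\psi\ge0$ is a bounded Borel function on
$\Delta$, H\"older's inequality and the superadditivity of
$u\mapsto u^q$ give, respectively,
\begin{equation}\label{eq:sandwich}
\int_0^1\Bigl(\int\psi\,dU_\omega\Bigr)^qd\omega\le\int\psi^q\,d\lambda,
\qquad
\int_0^1\Bigl(\int\psi\,dU^{\mathrm{at}}_\omega\Bigr)^qd\omega
\ge\int\psi^q\,d\kappa.
\end{equation}

If $B$ is clopen, dominated convergence shows that, as $l\to\infty$,
$$
\sum_{\substack{A\in\cD_l\\A\subseteq B}}\|U(A)\|_q^q
=
\int_0^1\int_BU_\omega(A_l(\xi))^{q-1}\,dU_\omega(\xi)\,d\omega
\longrightarrow\kappa(B).
$$
Thus $\kappa(B)\ge a_0$ whenever $B$ is clopen and $\mu(B)\ge1/2$. Every
finite set is disjoint from some such $B$, so $\kappa$ is not carried by
a countable set. Remove the atoms of $\lambda$ and consider the density
$d\kappa/d\lambda$. We obtain a Borel set $F_1$ and $c_0>0$ such that
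\begin{equation}\label{eq:F1}
\lambda(F_1)>0,
\qquad
\lambda|_{F_1}\text{ has no atoms},
\qquad
\kappa\ge c_0\lambda\ \text{ on }F_1.
\end{equation}

The next lemma replaces a sum of squares by the square of a single
vector, which can serve as a martingale difference.

\begin{lemma}\label{lem:vector}
Let $F\subseteq F_1$ be a Borel set with $\lambda(F)>0$. Let $\cF$ be a
finite algebra generated by dyadic intervals of $[0,1]$, and let
$\zeta>0$. Then there is $x\in X$ such that
$$
E_\cF x=0,
\qquad
\|x\|_p^p\le4\gamma^p\lambda(F),
\qquad
E_\cF U^{\mathrm{at}}(F)-\zeta\le E_\cF x^2\le E_\cF U(F)+\zeta.
$$
\end{lemma}

\begin{proof}
Fix $l$. Since $U(F\cap A)\in\cC(X)$, we can choose for each $A\in\cD_l$
a finite tuple $v_A$ of elements of $X$ so that
\begin{equation}\label{eq:approx}
\sum_{A\in\cD_l}\bigl\||v_A|^2-U(F\cap A)\bigr\|_q\le2^{-l}.
\end{equation}
Here $|\cdot|$ is the Euclidean norm, taken at each point of $[0,1]$. Let
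$v=(v_A)_{A\in\cD_l}$ be the concatenated tuple. We regard it as a
function from $[0,1]$ to a finite-dimensional Euclidean space. Its
dependence on $l$ is suppressed. As $l\to\infty$, we have
$|v|^2\to U(F)$ in $L^q$ and almost everywhere.

Let $n$ be the number of atoms of $\cF$. For each atom $I$, consider the
positive semidefinite matrix
$$
M_I=\frac1{|I|}\int_Iv(\omega)\otimes v(\omega)\,d\omega.
$$
There is $T>0$, independent of $l$ and $I$, with
$\operatorname{tr}M_I\le T$. Choose $\rho>0$ with $16n\rho T<\zeta^2$.
Let $Q$ be the orthogonal projection onto the span of all the vectors
$\int_Iv$ and all the eigenvectors of the matrices $M_I$ with eigenvalue
greater than $\rho$. Put $P=\mathrm{Id}-Q$. Then
$$
\|PM_IP\|\le\rho,
\qquad
\operatorname{rank}Q\le r:=n(1+T/\rho),
$$
and $r$ does not depend on $l$.

Let $g$ be a standard Gaussian vector, and put
$x=\langle g,Pv\rangle\in X$. Then $E_\cF x=0$. On the atom $I$, the value
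of $E_\cF x^2$ is $\langle PM_IPg,g\rangle$. This random variable has mean
equal to the value of $E_\cF|Pv|^2$ on $I$, and its variance is
$2\operatorname{tr}(PM_IP)^2\le2\rho T$. By Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
\bigl|E_\cF x^2-E_\cF|Pv|^2\bigr|\le\frac\zeta2
\end{equation}
on all atoms simultaneously, with probability greater than $1/2$. By
\eqref{eq:sandwich}, for large $l$ we also have
$$
\E\|x\|_p^p
=\gamma^p\bigl\||Pv|\bigr\|_p^p
\le\gamma^p\bigl\||v|^2\bigr\|_q^q
\le2\gamma^p\lambda(F).
$$
Markov's inequality therefore allows us to fix $g$ so that both
\eqref{eq:cheb} and $\|x\|_p^p\le4\gamma^p\lambda(F)$ hold.

Since $|Pv|\le|v|$, the required upper bound on $E_\cF x^2$ holds for
large $l$. For the lower bound, it is enough to prove that, for each atom
$I$,
\begin{equation}\label{eq:liminf}
\liminf_{l\to\infty}\int_I|Pv|^2\ge\int_IU^{\mathrm{at}}(F).
\end{equation}

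Let $\Pi_A$ be the coordinate projection onto the block of $v_A$. Fix
$\beta>0$, and call a cell $A$ \emph{exceptional} if $\|\Pi_AQ\|>\beta$.
The squared Hilbert--Schmidt norms of the operators $\Pi_AQ$ add up to
$\operatorname{rank}Q$. So there are at most $r/\beta^2$ exceptional
cells. For every other cell, $|\Pi_APv|\ge|v_A|-\beta|v|$. Consequently,
\begin{equation}\label{eq:Pv}
|Pv|^2
\ge
\sum_{A\in\cD_l}\bigl(|v_A|-\beta|v|\bigr)_+^2
-
\sum_{A\text{ exceptional}}|v_A|^2.
\end{equation}
By \eqref{eq:approx} and \eqref{eq:sandwich}, the last sum has $L^q$ norm
at most
$$
\frac r{\beta^2}\max_{A\in\cD_l}\lambda(F\cap A)^{1/q}+2^{-l}.
$$
This tends to zero because $\lambda|_{F_1}$ has no atoms.

The errors in \eqref{eq:approx} are summable in $l$. Hence, for almost
every $\omega$ and every $\xi\in F$,
$$
\liminf_{l\to\infty}|v_{A_l(\xi)}(\omega)|^2\ge m_\omega(\xi).
$$
Any finitely many distinct points eventually lie in distinct cells. Thus
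Fatou's lemma and \eqref{eq:Pv} give
$$
\liminf_{l\to\infty}\int_I|Pv|^2
\ge
\int_I\sum_{\xi\in F}
\Bigl(\sqrt{m_\omega(\xi)}-\beta\sqrt{U_\omega(F)}\Bigr)_+^2\,d\omega.
$$
Letting $\beta\downarrow0$ proves \eqref{eq:liminf} by monotone
convergence.
\end{proof}

By \eqref{eq:F1}, we can choose Borel sets $F_2,F_3,\dots$ such that each
$F_n$ is the disjoint union of $F_{2n}$ and $F_{2n+1}$, and these two sets
have equal $\lambda$-measure. Let $\zeta_n>0$ have sum $\zeta$, where
$\zeta$ will be small in terms of $p$ and $c_0$.

We construct finite algebras $\cF_0\subseteq\cF_1\subseteq\cdots$,
generated by dyadic intervals, and vectors $x_n\in X$. Suppose that
$\cF_{n-1}$ has been chosen so fine that $U(F_n)$ and
$U^{\mathrm{at}}(F_n)$ are close in $L^q$ to their conditional
expectations on $\cF_{n-1}$. Apply Lemma~\ref{lem:vector} to $F_n$ and
$\cF_{n-1}$, with a small error, to obtain $x_n$. Then choose $\cF_n$ fine
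enough for the next step, and so fine that
$$
d_n=E_{\cF_n}x_n
$$
is close to $x_n$ in $L^p$. This also makes $d_n^2$ close to $x_n^2$ in
$L^q$. Each of these errors can be made as small as we wish. We therefore
obtain martingale differences $d_n$ and functions $e_n\ge0$ with
$$
\|d_n\|_p^p\le4\gamma^p\lambda(F_n),
\qquad
\|x_n-d_n\|_p\le\zeta_n\lambda(F_n)^{1/p},
\qquad
\|e_n\|_q\le\zeta_n\lambda(F_n)^{1/q},
$$
and
\begin{equation}\label{eq:var}
U^{\mathrm{at}}(F_n)-e_n
\le
E_{\cF_{n-1}}d_n^2
\le
U(F_n)+e_n.
\end{equation}

Let $(y_n)$ be a finitely supported scalar sequence, and put
$$
\psi=\sum_ny_n^2\one_{F_n},
\qquad
N=\Bigl(\int\psi^q\,d\lambda\Bigr)^{1/p}.
$$
Since $q\ge1$,
$$
\sum_n|y_n|^p\lambda(F_n)\le N^p.
$$
In particular, $|y_n|\lambda(F_n)^{1/p}\le N$ for every $n$. It follows
that
$$
\sum_n|y_n|^p\|d_n\|_p^p\le4\gamma^pN^p,
\qquad
\Bigl\|\sum_ny_n(x_n-d_n)\Bigr\|_p\le\zeta N,
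\qquad
\Bigl\|\sum_ny_n^2e_n\Bigr\|_q\le\zeta N^2.
$$
By \eqref{eq:var}, \eqref{eq:sandwich} and \eqref{eq:F1},
$$
\bigl(c_0^{1/q}-\zeta\bigr)N^2
\le
\Bigl\|\sum_ny_n^2E_{\cF_{n-1}}d_n^2\Bigr\|_q
\le
(1+\zeta)N^2.
$$
If $\zeta$ is small enough, Theorem~\ref{thm:BR} now gives
$$
c_0^{1/p}N\lesssim\Bigl\|\sum_ny_nx_n\Bigr\|_p\lesssim N.
$$

Let $(\chi_n)_{n\ge1}$ be the nonconstant Haar functions on $[0,1]$,
normalized in $L^\infty$ and listed in their usual order. The functions
$\one_{F_n}$, under the probability measure $\lambda|_{F_1}/\lambda(F_1)$,
have the same joint law as the functions $\chi_n^2$. By Paley's square
function inequality for the Haar system,
$$
N
=
\lambda(F_1)^{1/p}\Bigl\|\Bigl(\sum_ny_n^2\chi_n^2\Bigr)^{1/2}\Bigr\|_p
\asymp
\lambda(F_1)^{1/p}\Bigl\|\sum_ny_n\chi_n\Bigr\|_p.
$$
Thus $(x_n)$ is equivalent to $(\chi_n)$. The closed span of $(\chi_n)$ is
the space of mean-zero functions, which contains an isometric copy of
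$L^p$. This proves Proposition~\ref{prop:linear}, and hence
Theorem~\ref{thm:main}.

\section{Deduction of the uniqueness theorem}

We first apply Theorem~\ref{thm:main} to maps defined on all of $L^p$.

\begin{theorem}[Linearization of coarse Lipschitz embeddings]\label{thm:embed}
Let $2<p<\infty$, and let $X$ be a subspace of $L^p$. If $L^p$ admits a
coarse Lipschitz embedding into $X$, then $X$ contains a subspace
isomorphic to $L^p$.
\end{theorem}

\begin{proof}
Let $F:L^p\to X$ satisfy \eqref{eq:CL}. Take $\delta$ as in
Theorem~\ref{thm:main} with $D=4L^2$, and put $s=2L^2/\delta$. If
$\|x-y\|_p\ge\delta$, then
$$
\frac{\|x-y\|_p}{2L}
\le
\frac{\|F(sx)-F(sy)\|_p}{s}
\le
2L\|x-y\|_p.
$$
So every $\delta$-net of the unit ball embeds into $X$ with distortion at
most $D$, and Theorem~\ref{thm:main} applies.
\end{proof}

The rest of the argument is classical. It uses the following two results.
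For the first, see \cite{HM} or \cite[Chapter~7]{BL}. The second is
contained in \cite[Theorem~9.1]{JMST}.

\begin{theorem}[Heinrich--Mankiewicz]\label{thm:HM}
Let $X$ be a separable Banach space, let $Y$ be reflexive, and let
$u:X\to Y$ be a bi-Lipschitz embedding. Then $X$ is isomorphic to a
subspace of $Y$. If, in addition, $u(X)$ is a Lipschitz retract of $Y$,
then $X$ is isomorphic to a complemented subspace of $Y$.
\end{theorem}

\begin{theorem}[Johnson--Maurey--Schechtman--Tzafriri]\label{thm:JMST}
Let $1<p<\infty$. Every subspace of $L^p$ that is isomorphic to $L^p$
contains a further subspace that is isomorphic to $L^p$ and complemented
in $L^p$.
\end{theorem}

\begin{theorem}[Uniqueness of the uniform and coarse structure]\label{thm:unique}
Let $2<p<\infty$. Every Banach space that is uniformly homeomorphic to
$L^p$, or coarsely equivalent to $L^p$, is linearly isomorphic to $L^p$.
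\end{theorem}

\begin{proof}
It is enough to treat a coarse equivalence, given by maps $F:L^p\to X$
and $F':X\to L^p$. We recall from \cite{HM} why $X$ is isomorphic to a
complemented subspace of $L^p$.

The image under $F$ of a countable dense set is $C$-dense in $X$ for some
finite $C$. By scaling, $X$ is separable. Let $\mathcal U$ be a free
ultrafilter on $\mathbb N$. The formulas
$$
(x_n)\mapsto\Bigl(\frac{F(nx_n)}n\Bigr),
\qquad
(y_n)\mapsto\Bigl(\frac{F'(ny_n)}n\Bigr)
$$
define mutually inverse Lipschitz maps between the ultrapowers
$Y=(L^p)_{\mathcal U}$ and $X_{\mathcal U}$. The space $Y$ is an $L^p$
space over some measure, so it is reflexive. The first part of
Theorem~\ref{thm:HM} shows that $X$ is reflexive. Weak limits along
$\mathcal U$ then define a projection from $X_{\mathcal U}$ onto $X$.
Hence the image of $X$ in $Y$ is a Lipschitz retract, and $X$ is
isomorphic to a complemented subspace of $Y$. That subspace lies in a
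separable sublattice of $Y$, and such a sublattice is isometric to a
complemented subspace of $L^p$.

We may therefore assume that $X$ is a complemented subspace of $L^p$.
Since $F$ is a coarse Lipschitz embedding, Theorem~\ref{thm:embed} shows
that $X$ contains a copy of $L^p$. By Theorem~\ref{thm:JMST}, it contains
a complemented copy. Write
$$
X\cong L^p\oplus Z_1,
\qquad
L^p\cong X\oplus Z_2.
$$
Since $L^p\cong\ell^p(L^p)$, Pe{\l}czy\'nski's decomposition method gives
$$
X\cong L^p\oplus L^p\oplus Z_1\cong L^p\oplus X
\cong\ell^p(X\oplus Z_2)\oplus X
\cong\ell^p(X\oplus Z_2)\cong L^p.
\qedhere
$$
\end{proof}

Neither hypothesis on $p$ and $X$ in Theorem~\ref{thm:main} can be
dropped. This is seen from the Mazur maps, which also underlie Ribe's
example \cite{Ribe84}. For fixed $p$ and $\delta$, the map
$x\mapsto\operatorname{sign}(x)|x|^{p/r}$ embeds any $\delta$-net of the
unit ball of $L^p$ into $L^r$, with distortion tending to $1$ as
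$r\downarrow p$. On the other hand, $L^r$ contains no isomorphic copy of
$L^p$ when $r>p$ and $p\ne2$. So for $p>2$ the theorem fails if $X$ is not
required to be a subspace of $L^p$.

When $1<p<r\le2$, the space $L^r$ is isometric to a subspace of $L^p$, so
the theorem also fails for $1<p<2$. A proof of uniqueness in that range
would have to use more than a bi-Lipschitz copy of a net in a subspace of
$L^p$, and we leave it open.

\end{document}
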